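\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\medskip\par\noindent}

\begin{document}

\title{Non-uniqueness for the attractive Riesz flow with degenerate diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the aggregation--diffusion equation with attractive potential $(-\Delta)^{-s}\rho$, $0<s<1$, and diffusion $\Delta(\rho^\gamma)$. For $\gamma>1+\frac1{1-s}$ we construct small H\"older continuous data which have a continuum of bounded, energy dissipating solutions, even in dimension one. The proof uses an unstable chain of infinitely many droplets, along which a cascade of mergers arrives from arbitrarily small scales.
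\end{abstract}

\section{Introduction}

\subsection{Main result}

We study the Cauchy problem
\begin{equation}\label{eq:main}
\partial_t\rho+\nabla\cdot(\rho u)=\nu\Delta(\rho^\gamma),\qquad u=c_K\Lambda^{-2s}\nabla\rho,
\end{equation}
for a density $\rho\ge0$ on $\Omega=\R^d$ or $\T^d$, where $\Lambda=(-\Delta)^{1/2}$, $0<s<1$, $\gamma>1$ and $\nu>0$. We take $c_K>0$, so that the interaction is attractive. Let $g$ be the kernel of $\Lambda^{-2s}$; on $\R$ with $s\ge\frac12$ it is a negative multiple of $\log|x|$ or $|x|^{2s-1}$. The equation is the Wasserstein gradient flow of
\[
\mathcal F(\rho)=\frac{\nu}{\gamma-1}\int\rho^\gamma\,dx-\frac{c_K}2\iint g(x-y)\rho(x)\rho(y)\,dx\,dy.
\]
A \emph{dissipative solution} is a weakly continuous curve $0\le\rho\in L^\infty([0,\infty);L^1\cap L^\infty)$ such that
\[
\partial_t\rho+\nabla\cdot(\rho v)=0,\qquad \rho v=\rho u-\nu\nabla\rho^\gamma,\qquad
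\mathcal F(\rho(t))+\int_0^t\!\!\int\rho|v|^2\le\mathcal F(\rho(0))\quad\text{for all }t.
\]
The first two identities hold in distributions, with the usual interpretation
\[
\int\rho u\cdot\psi=\frac{c_K}2\iint\nabla g(x-y)\cdot(\psi(x)-\psi(y))\,\rho(x)\rho(y).
\]

\begin{theorem}\label{thm}
Let $\gamma>\gamma_*:=1+\frac1{1-s}$, and consider either of the following cases:
\begin{enumerate}
\item $\Omega=\R$, or $\Omega=\T^d$ with $d\ge1$, and $0<s<1$;
\item $\Omega=\R^d$ with $d\ge2$, and $\frac15\le s<1$.
\end{enumerate}
For every $0<a<2-2s$ there is a compactly supported $0\le\rho_0\in C^a(\Omega)$, of arbitrarily small norm, for which \eqref{eq:main} has a continuum of distinct dissipative solutions.

More precisely, there are $T>0$ and dissipative solutions $\rho^\tau$, $0\le\tau\le T$, with datum $\rho_0$, such that $\rho^\tau=\rho^T$ on $[0,\tau]$. For $\tau<T$, the solutions $\rho^\tau$ and $\rho^T$ differ at times arbitrarily close to $\tau$.
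\end{theorem}

\subsection{Previous works}

With $\nu=0$ and $c_K<0$, equation \eqref{eq:main} is the fractional porous medium flow of Caffarelli and V\'azquez \cite{CV}; see \cite{TGJ} for a recent account. Choi and Jeong \cite{CJ} proved local well-posedness in Sobolev spaces for that flow, and for \eqref{eq:main} with $\gamma=1$ and either sign of $c_K$. Their exponent $\alpha$ is $d-2s$. The case $\gamma\neq1$ arises as the large friction limit of the Euler--Riesz system with pressure $\rho^\gamma$, and the convergence theorem of \cite{CJ2} assumes a regular solution of the limit equation. In \cite[Section 1.3]{CJ} they note that their theory extends to $\gamma>1$ for densities bounded away from zero, and leave the case with vacuum open. Theorem \ref{thm} shows that with vacuum uniqueness itself can fail.

Equation \eqref{eq:main} is also the Keller--Segel model with Riesz attraction \cite{CCY}. Our exponents lie in the diffusion-dominated regime $\gamma>2-2s/d$, whose ground states are studied in \cite{CHMV}. Bounded solutions are unique for smooth kernels \cite{BS} and for the Newtonian kernel $s=1$ \cite{BRB,CLM}. For $0<s<1$, weak solutions were constructed in various ranges by Zhang \cite{Z} and by Huang, Mainini, V\'azquez and Volzone \cite{HMVV}. As far as we know, it was open whether bounded solutions with vacuum are unique for these kernels and $\gamma>1$.

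Deriving non-uniqueness from instability at small scales is an idea from fluid mechanics \cite{JS,Vi,ABC}. Cascades from infinite frequency are used in \cite{CP}, and disturbances arriving from infinity are a classical source of non-uniqueness for infinite particle systems \cite{La}. We use no external force and no convex integration. The classical tools we borrow are Wa\.zewski's retraction argument \cite{W} and the comparison of repeated integrals for the porous medium equation \cite{V}.

\subsection{Remarks}

\noindent\textit{The exponent $\gamma_*$.} Linearizing at a constant $\bar\rho$ gives the growth rate $c_K\bar\rho|\zeta|^{2-2s}-\nu\gamma\bar\rho^{\gamma-1}|\zeta|^2$ at frequency $\zeta$. Its maximum is a multiple of $\bar\rho^{(1-(1-s)(\gamma-1))/s}$, which is unbounded as $\bar\rho\to0$ exactly when $\gamma>\gamma_*$. Thus the theorem covers every $\gamma$ for which this rate is unbounded near vacuum. Note that $\gamma_*\to\infty$ as $s\to1$, in agreement with Newtonian uniqueness. We do not prove uniqueness for $\gamma\le\gamma_*$.

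\medskip
\noindent\textit{The data.} The datum is a sum of smooth bumps accumulating at a point, a hyperplane or a sphere. If $\rho_0\in C^a$ with $a>2-2s$, the initial velocity is Lipschitz. The construction reaches every exponent below this one. It does not treat smooth data or repulsive interactions.

\medskip
\noindent\textit{The restriction in Case 2.} On $\R^d$ our solutions are radial. We need $s\ge\frac15$ only to neglect the force that a thin curved shell exerts on itself.

\section{Ideas and Proofs}

Subsection \ref{sec:formal} describes the mechanism. The proof is in Subsection \ref{sec:proof} and does not rely on that discussion. Throughout,
\[
k=3-2s\in(1,3),\qquad f(z)=z|z|^{-k},\qquad\text{so that}\quad\gamma_*=\frac{k+1}{k-1}.
\]

\subsection{Formal discussion}\label{sec:formal}

In one dimension, a droplet of mass $m$ in equilibrium has width $w$ with $m^{\gamma-2}\approx w^{\gamma+1-k}$. Two such droplets at distance $r$ collide in time $r^k/m$. When $\gamma>\gamma_*$, and only then, we can have both $w\ll r$ and $r^k/m\ll1$ as $m\to0$. Small droplets then behave like point masses obeying $\dot x_i=\sum_{j\ne i}m_jf(x_j-x_i)$, on arbitrarily short time scales.

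Place masses $m_j=(\omega q^k)^j$ near the points $(-q)^j$, with $q\ll1$. Let $\ell_i=|x_i-x_{i+1}|$ and $\ell_i/\ell_{i-1}=qe^{z_i}$. To leading order the ratios decouple:
\[
\dot z_i\approx m_{i-1}\ell_{i-1}^{-k}\,\big(k-\omega e^{-kz_i}\big).
\]
For $\omega\approx k$, each $z_i$ sits at an unstable equilibrium, with growth rate of order $k^i$. We build two kinds of solutions.
\begin{itemize}
\item \emph{The quiet solution.} If the initial positions are tuned correctly, all the $z_i$ stay small for a fixed time.
\item \emph{The cascade.} The mass at $x_{n+1}$ lies between $x_n$ and $x_{n-1}$ and pulls them together. If it falls onto $x_{n-1}$, then $x_n$ loses this pull. The effect is small but has a definite sign, and it makes $x_n$ fall onto $x_{n-2}$. The $n$-th step takes time $O(k^{-n}|\log q|)$. These times are summable, so the cascade can start from $n=\infty$.
\end{itemize}

\subsection{Proof}\label{sec:proof}

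\begin{proof}[Proof of Theorem \ref{thm}]
Rescaling $\rho$ and $t$, we take $c_K=\nu=1$. On $\T^d$ we seek functions of one variable, so it suffices to treat $\T$. Three lemmas are stated along the way and proved at the end.

\step{Regularization}
On $\R^d$, define $g_\e$ by replacing $|x|$ with $(|x|^2+\e^2)^{1/2}$ in $g$. On $\T$, periodize the derivative of this kernel. Consider
\begin{equation}\label{eq:reg}
\partial_t\rho+\nabla\cdot(\rho\nabla g_\e*\rho)=\Delta(\rho^\gamma)
\end{equation}
with bounded, compactly supported, non-negative data. We use the following standard facts. The energy is geodesically semiconvex, so there is a unique global gradient flow. It depends continuously on the datum in the Wasserstein distance, preserves symmetries and satisfies the energy identity \cite{AGS}. As a solution of a porous medium equation with smooth drift, it is bounded on bounded time intervals, continuous for $t>0$, and has finite propagation \cite{KL,KZ}.

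\begin{lemma}\label{lem:compact}
Solutions of \eqref{eq:reg} are bounded in terms of the $L^1\cap L^\infty$ norm of their data, uniformly in $\e$ and $t$. Suppose $\e\to0$ and the data are uniformly bounded, supported in a fixed ball, and convergent in $L^1$. Then a subsequence converges weakly, locally uniformly in time, to a dissipative solution.
\end{lemma}

All solutions of \eqref{eq:reg} below will therefore have a common bound.

\step{Reduction to one variable}
We will work with a density $\sigma(y,t)$ supported in a small interval around $y=0$ and solving
\begin{equation}\label{eq:1d}
\partial_t\sigma+\partial_y\Big(\sigma\int K(y,y')\sigma(y')\,dy'\Big)=\partial_y^2\big(D(y)\sigma^\gamma\big),
\end{equation}
where $D$ is smooth and positive. After a constant change of time, the kernel has the following properties, uniformly in $\e$. With $z=y'-y$,
\begin{gather}
|K(y,y')+K(y',y)|\le C|z|^{-\vartheta},\qquad K(y,y')\operatorname{sgn}z\ge-C|z|^{-\vartheta},\label{eq:K1}\\
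\left.\begin{aligned}K&=\kappa(y)f(z)\,(1+O(|z|^{\delta_0})),\\ \partial_yK&=(k-1)\kappa(y)|z|^{-k}(1+O(|z|^{\delta_0}))\end{aligned}\ \right\}\quad\text{if }|z|\ge\sqrt\e.\label{eq:K2}
\end{gather}
Here $\delta_0>0$, $0<\vartheta<1-1/k$, and $\kappa$ is smooth with $\kappa(0)=1$.

On $\R$ this holds with $\sigma=\rho$ and $K=z(z^2+\e^2)^{-k/2}$. On $\T$ one adds a smooth odd function of $z$.

In Case 2, let $\rho$ be radial and supported near $r=|x|=1$. Use the harmonic coordinate $y=\int_1^r\varrho^{1-d}d\varrho$ and put $\sigma=|S^{d-1}|r^{2d-2}\rho$. Since $\Delta[\psi(y)]=r^{2-2d}\psi''(y)$, we obtain \eqref{eq:1d} with
\[
K=c\,r^{1-d}\partial_r\big[(rr')^{s-d/2}H(Y)\big],\quad Y=\frac{(r-r')^2+\e^2}{rr'},\quad H(Y)=\int_{S^{d-1}}(Y+|e_1-\theta|^2)^{s-d/2}d\theta.
\]
Flattening the sphere near $e_1$ gives, as $Y\to0$,
\[
H'=-c'Y^{-k/2}(1+O(Y^{\delta_0})),\qquad H''=\tfrac k2c'Y^{-k/2-1}(1+O(Y^{\delta_0})).
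\]
Also $H+Y|H'|\le CY^{-\vartheta/2}$ for every $\vartheta>\max(k-2,0)$. Hence $K$ equals $2cr^{1-d}(rr')^{s-1-d/2}(r-r')H'(Y)$ up to $O(|z|^{-\vartheta})$. Together with one more differentiation, this gives \eqref{eq:K1} and \eqref{eq:K2}. We can take $\vartheta<1-1/k$ because $k\le13/5$.

\step{Narrow groups}
A \emph{group} is a part of $\sigma$ separated from the rest by vacuum. Let it have mass $M$ and center of mass $x$, and write $\sigma$ for its density. We call it \emph{$W$-narrow} if for all $\zeta\in\R$
\begin{equation}\label{eq:narrow}
G(\zeta):=\int(y-x-\zeta)_+\,\sigma(y)\,dy\le\Phi(\zeta):=\frac M{W^2}\int(y-\zeta)_+(W-|y|)_+\,dy.
\end{equation}
This is domination in convex order by a triangular density. It passes to weak limits and implies that the support lies in $[x-W,x+W]$. Conversely, any density whose support has diameter at most $W/3$ satisfies \eqref{eq:narrow}. Indeed, it is dominated by two equal atoms at $x\pm W/3$, and these are dominated by the triangle.

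\begin{lemma}\label{lem:narrow}
There is $c>0$ with the following property. Suppose that, on a time interval, the rest of the mass stays at distance at least $3W$ from $x(t)$, and its velocity field is $L$-Lipschitz on $[x(t)-2W,x(t)+2W]$. Suppose also that
\[
LW^k\le cM,\qquad M^{\gamma-2}\le cW^{\gamma+1-k},\qquad W^{k-1}\le cM^\vartheta,\qquad\sqrt\e\le cM.
\]
If the group is $W$-narrow initially, it remains so on this interval.
\end{lemma}

\step{Chains}
Fix $0<\delta\le\delta_0$ so small that
\begin{equation}\label{eq:delta}
(k-\delta)(\gamma-2)>(1+\delta)(\gamma+1-k),\quad(k-\delta)(1-\vartheta)>1+\delta,\quad k-\delta>(1+\delta)(1+a).
\end{equation}
The first condition is the only use of $\gamma>\gamma_*$, apart from $\gamma>2$. Next we choose $q$ small, and then $R$ small depending on $q$. Constants $C$ are independent of $q$, $R$, $\e$ and all indices, and $o(1)$ tends to zero as $q\to0$, uniformly in everything else. We write $X\asymp Y$ if $X/Y\in[1/C,C]$.

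For a number $\omega=k+O(q)$, to be fixed by Lemma \ref{lem:ode}, put
\[
\mu=\omega q^k,\quad\beta=\mu q,\quad r_j=Rq^j,\quad m_j=R^k\mu^j,\quad w_j=r_j^{1+\delta},\quad A_j=k^2\omega^{j-1}.
\]
For small $q$ we have $\omega q^\delta\le\frac12$, and thus $r_j^k\le m_j\le r_j^{k-\delta}$.

A \emph{chain of length $n$} is a sum of groups $0,\dots,n+1$, with centers
\[
x_1<x_3<\dots<x_2<x_0,
\]
of the following kind. For $j<n$, group $j$ has mass $M_j=m_j$ and is $w_j$-narrow. For $j=n,n+1$, it has mass $M_j=m_j/(1-\mu^2)$ and is $40w_j$-narrow. The total mass does not depend on $n$. We set
\[
\ell_i=|x_i-x_{i+1}|,\qquad z_i=\log\frac{\ell_i}{q\ell_{i-1}}\quad(1\le i\le n),\qquad\xi=\frac{\ell_n}{\ell_{n-1}}=qe^{z_n}.
\]
The point $x_{n+1}$ lies between $x_n$ and $x_{n-1}$, at distance $(1-\xi)\ell_{n-1}$ from the latter.

\begin{lemma}\label{lem:ode}
There is $\omega=k+O(q)$ such that the following holds for $4\le n\le N$, if $\e$ is small depending on $N$. A chain of length $n$ remains one as long as
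\begin{equation}\label{eq:range}
|x_0|=O(R),\quad \ell_0=R(1+O(q)),\quad\sum_{i<n}|z_i|\le q^{1/4},\quad z_n\ge-1,\quad(1-\xi)\ell_{n-1}\ge10w_{n-1}.
\end{equation}
During this time $|\dot x_0|+|\dot\ell_0|\le CR$, and for $1\le i<n$,
\begin{equation}\label{eq:zi}
\dot z_i=A_i\big[(1+o(1))z_i+P_i+E_i\big].
\end{equation}
Here $P_i=0$ for $i<n-1$, $P_{n-1}\asymp\beta(1-e^{-(k-1)z_n})$, and
\begin{equation}\label{eq:Ei}
\begin{split}
|E_i|\le{}&Cq\omega^{-i}+\sum_{l<i}(Cq)^{i-l}|z_l|+\sum_{i<l<n}(C\beta)^{l-i}|z_l|\\
&+C\mu(C\beta)^{n-1-i}\big(\beta+\mu_i|\xi-q|(1-\xi)^{1-k}\big),
\end{split}
\end{equation}
with $\mu_{n-1}=\mu$ and $\mu_i=1$ otherwise. If $\xi\le\frac12$, then
\begin{equation}\label{eq:zn}
\dot z_n=A_n\Big[(1+o(1))\frac{1-e^{-kz_n}}k+P_n+E_n\Big],
\end{equation}
where $P_n\asymp\xi-q$ and $|E_n|\le Cq\omega^{-n}+\sum_{l<n}(Cq)^{n-l}|z_l|+C\beta$. If $\xi\ge\frac12$, then $\dot z_n\asymp A_n(1-\xi)^{1-k}$.
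\end{lemma}

We take $T=q$ and use this lemma only for $t\le2T$. The first two conditions in \eqref{eq:range} will then follow from the bound on $\dot x_0$ and $\dot\ell_0$.

\step{The quiet solution}
Fix a smooth even probability density $\chi$ supported in $[-\frac16,\frac16]$. For large $N$, consider the box
\[
Q=\big\{z\in\R^N:|z_i|\le B_i\big\},\qquad B_i=\sqrt q\,(\omega^{-i}+\omega^{i-N}).
\]
Given $p\in Q$, let $x_0=0$ and $x_1=-R$, and choose the other centers so that $z=p$. Solve \eqref{eq:reg}, with $\e=\e_N$ small, from the chain of length $N$
\begin{equation}\label{eq:datum}
\sum_{j=0}^{N+1}\frac{M_j}{w_j}\,\chi\Big(\frac{y-x_j}{w_j}\Big).
\end{equation}
The resulting curve $z(t;p)$ is continuous in $(t,p)$ while it is near $Q$, and Lemma \ref{lem:ode} applies there.

We have $B_l\le\omega^{|l-i|}B_i$ and $|\xi-q|\le Cq|z_N|$. Therefore $|P_i|+|E_i|=o(1)B_i$ on $Q$, for every $i\le N$. It follows that $z_i\dot z_i>0$ whenever $z\in Q$ and $|z_i|=B_i$. So a trajectory on $\partial Q$ leaves $Q$ immediately.

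If every trajectory left $Q$ before time $T$, the exit time would be continuous in $p$. The exit point would then define a retraction of $Q$ onto $\partial Q$, which is impossible. Hence some $p^N\in Q$ has $z(t;p^N)\in Q$ on $[0,T]$.

Let $N\to\infty$ and $\e_N\to0$ along a subsequence on which every $p^N_i$ converges. The data \eqref{eq:datum} converge in $L^1$ to
\[
\sigma_0=\sum_{j\ge0}\frac{m_j}{w_j}\,\chi\Big(\frac{y-x_j}{w_j}\Big),
\]
which defines $\rho_0$. Its $C^a$ norm is at most $C\sum m_jw_j^{-1-a}$. By \eqref{eq:delta}, this is finite and tends to zero with $R$.

Lemma \ref{lem:compact} gives a dissipative solution $\rho^T$ with this datum. For every $t\le T$, it is a sum of $w_j$-narrow groups of masses $m_j$, $j\ge0$, with
\begin{equation}\label{eq:quiet}
\ell_0=R(1+O(q)),\qquad|z_i(t)|\le\sqrt q\,\omega^{-i}\quad(i\ge1).
\end{equation}

\step{The cascade}
Fix $\tau\in[0,T)$ and a large $N$. Keep the groups $j<N$ of $\rho^T(\tau)$. Replace the others by two bumps as in \eqref{eq:datum}, one at $x_N(\tau)$ and the other placed so that $z_N=\mu$. These data are uniformly bounded and converge to $\rho^T(\tau)$ in $L^1$ as $N\to\infty$. Solve \eqref{eq:reg} from time $\tau$, with $\e=\e_N$ small. Put
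\[
\eta=\frac{k-1}8<\frac14,\qquad h=q^{2+4\eta},\qquad b_i(t)=\sqrt q\,\omega^{-i}e^{3A_i(t-\tau)}.
\]
Note that $\beta/h=q^{4\eta+o(1)}$. We say that $(H_n)$ holds at time $t_n$ if the solution is then a chain of length $n$ and
\[
\mu q^\eta\le z_n\le\mu q^{-\eta},\qquad|z_i|\le\mu h^{n-i}+b_i(t_n)\quad(i<n).
\]
By \eqref{eq:quiet}, $(H_N)$ holds at $t_N=\tau$.

We claim that there is $n_*$, independent of $N$, such that for $n_*<n\le N$, $(H_n)$ implies $(H_{n-1})$ at a time
\begin{equation}\label{eq:time}
t_n<t_{n-1}\le t_n+(2+2\eta)|\log q|/A_{n-1}.
\end{equation}
Summing \eqref{eq:time}, all times in the $n$-th step satisfy $t-\tau\le C|\log q|/A_n$. If $n_*$ is large depending on $q$ and $R$, this implies
\begin{equation}\label{eq:noise}
b_i(t)\le2\sqrt q\,\omega^{-i}+\mu h^{n-i}\qquad(i\le n).
\end{equation}
Indeed, the exponential in $b_i$ is at most $2$ when $n-i$ exceeds a number depending on $q$. For the remaining $i$, we have $b_i(t)\le q^{-C}\omega^{-i}$, which tends to zero as $n\to\infty$. We also take $n_*$ so large that $\omega^{-n_*}$ and $r_{n_*}^\delta$ are negligible compared with $\mu h^2$.

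Assume $(H_n)$. Let $t_{n-1}$ be the first time at which $(1-\xi)\ell_{n-1}=10w_{n-1}$, and set
\[
\Theta(t)=\xi(t)-q+hq^{-\eta}e^{A_{n-1}(t-t_n)}.
\]
We argue by continuity on the time interval allowed by \eqref{eq:time}, up to $t_{n-1}$. There $\Theta\le2$. The bootstrap assumption is
\begin{equation}\label{eq:boot}
|z_i(t)|\le q^{-\eta}\mu h^{n-1-i}\Theta(t)+b_i(t)\qquad(i<n).
\end{equation}

\emph{Motion of the last group.} By \eqref{eq:noise} and \eqref{eq:boot}, $E_n=o(1)\mu q^\eta$. Hence $z_n$ increases. While $\xi\le1/|\log q|$, the term $P_n$ is also negligible in \eqref{eq:zn}, and
\begin{equation}\label{eq:fall}
\frac d{dt}\big(e^{kz_n}-1\big)=(1+o(1))A_n\big(e^{kz_n}-1\big).
\end{equation}
Afterwards $\dot z_n\asymp A_n(1-\xi)^{1-k}$, and this second phase lasts $o(1)|\log q|/A_n$.

In \eqref{eq:fall}, the quantity $e^{kz_n}-1$ grows from at least $q^{k+\eta}$ to $q^{-k+o(1)}$. Since $A_n=(k+o(1))A_{n-1}$, we obtain
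\[
A_{n-1}(t_{n-1}-t_n)\le(2+\eta+o(1))|\log q|,
\]
which gives \eqref{eq:time}. Similarly, if $t_*$ is the time at which $z_n=1$, then
\begin{equation}\label{eq:travel}
A_{n-1}(t_{n-1}-t_*)=(1+o(1))|\log q|.
\end{equation}
In the first phase, $\xi-q$ grows at logarithmic rate at least $(1-o(1))A_{n-1}$, because $\xi-q\le\xi(1-e^{-kz_n})$. Consequently, for $t_n\le t'\le t$,
\begin{equation}\label{eq:Theta}
e^{(1+o(1))A_{n-1}(t-t')}\Theta(t')\le q^{-o(1)}\Theta(t),\qquad\int_{t_n}^tA_{n-1}(1-\xi)^{1-k}dt'\le C|\log q|.
\end{equation}

\emph{Motion of the other groups.} Insert \eqref{eq:boot} and \eqref{eq:noise} into \eqref{eq:Ei}. Using $\beta/h=q^{4\eta+o(1)}$ and $\Theta\ge hq^{-\eta}$, we get
\[
|E_i|\le q^{2\eta}\mu h^{n-1-i}\,\Theta\,(1-\xi)^{1-k}+Cq\omega^{-i}\qquad(i<n).
\]
By $(H_n)$, we also have $|z_i(t_n)|\le q^\eta\mu h^{n-1-i}\Theta(t_n)+b_i(t_n)$.

Apply Duhamel's formula to \eqref{eq:zi}. The terms containing $\Theta$ are handled by \eqref{eq:Theta}. The remaining ones are bounded by $b_i$, since $\dot b_i\ge A_i(2b_i+Cq\omega^{-i})$. We find
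\begin{equation}\label{eq:duhamel}
\Big|z_i(t)-\int_{t_n}^te^{(1+o(1))A_i(t-t')}A_iP_i\,dt'\Big|\le q^{\eta-o(1)}\mu h^{n-1-i}\Theta(t)+b_i(t).
\end{equation}
The integral vanishes unless $i=n-1$. In that case
\[
0\le P_{n-1}\le C\beta z_n\le C\mu(\xi-q),
\]
so the integral is at most $q^{-o(1)}\mu\Theta(t)$. This strictly improves \eqref{eq:boot} and closes the bootstrap.

\emph{The next group starts to fall.} For $t\ge t_*$ we have $P_{n-1}\ge\beta/C$. By \eqref{eq:travel}, the integral in \eqref{eq:duhamel} for $i=n-1$ is therefore at least $\beta q^{-1+o(1)}=\mu q^{o(1)}$ at time $t_{n-1}$. It dominates the error. Thus, at $t_{n-1}$,
\[
z_{n-1}=\mu q^{o(1)},\qquad|z_i|\le q^{\eta/2}\mu h^{n-1-i}+b_i\quad(i<n-1).
\]
At this time, groups $n-1$ and $n+1$ together have diameter at most $12w_{n-1}$. Their total mass is $m_{n-1}/(1-\mu^2)$. We regard them from now on as one $40w_{n-1}$-narrow group, and obtain a chain of length $n-1$. Changing the center affects only $z_{n-2}$ and $z_{n-1}$, by the negligible amount $O(r_{n-1}^\delta)$. This proves $(H_{n-1})$ and the claim.

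\step{Conclusion}
Let $N\to\infty$. Lemma \ref{lem:compact} gives a dissipative solution on $[\tau,\infty)$ starting from $\rho^T(\tau)$. Join it to $\rho^T|_{[0,\tau]}$ and call the result $\rho^\tau$. The two energy inequalities add, so $\rho^\tau$ is a dissipative solution with datum $\rho_0$.

For a density on our interval with total mass $\sum m_j$, cut off consecutive masses $m_0,m_2,\dots$ from the right and $m_1,m_3,\dots$ from the left. Let $X_j$ be the center of the piece of mass $m_j$. Each $X_j$ is continuous under weak convergence.

Fix $n>n_*$. The approximate cascades satisfy $|X_{n+1}-X_{n-1}|\le12w_{n-1}$ at time $t_{n-1}$. Passing to a subsequence, $\rho^\tau$ satisfies this inequality at some time in $[\tau,\tau+C|\log q|/A_n]$. On the other hand, \eqref{eq:quiet} shows that $\rho^T$ has $|X_{n+1}-X_{n-1}|\ge r_{n-1}/2$ throughout $[0,T]$.

Letting $n\to\infty$, we see that the two solutions differ at times arbitrarily close to $\tau$. In particular, the solutions $\rho^\tau$, $0\le\tau\le T$, are pairwise distinct.
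\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:compact}]
For large $p$, put $P=(p+\gamma-1)/2$ and $w=\rho^P$. We have $\int\Delta g_\e=0$ and $|\Delta g_\e(x)|\le C|x|^{-d-2+2s}$. Testing with $\rho^{p-1}$ and symmetrizing gives
\[
\frac d{dt}\int\rho^p+2\|\nabla w\|_{L^2}^2\le Cp\iint\frac{(\rho^p(x)-\rho^p(y))(\rho(x)-\rho(y))}{|x-y|^{d+2-2s}}\,dx\,dy.
\]
Fix $\theta\in(1-s,1)$, and let $p'=p+1-(\gamma-2)\theta/(1-\theta)\in[1,p+1]$. For $0\le t\le1$ we have $1-t^p\le2(1-t^P)$ and $1-t\le1-t^P$. Hence
\[
(A^p-B^p)(A-B)\le2(A^P-B^P)^{2\theta}A^{p'(1-\theta)}\qquad(A\ge B\ge0).
\]
By H\"older's inequality at fixed $x-y$, the region $|x-y|\le1$ contributes at most $C\|\nabla w\|_{L^2}^{2\theta}(\int\rho^{p'})^{1-\theta}$ to the double integral. The rest contributes at most $C\int\rho^{p+1}$. Since $p+1\le2P$, Young's inequality yields
\[
\frac d{dt}\int\rho^p+\int\rho^p+\|\nabla w\|_{L^2}^2\le p^C\int(\rho+w^2).
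\]
The Gagliardo--Nirenberg inequality and conservation of mass now bound any fixed $L^p$ norm. By Nash's inequality,
\[
p^C\int w^2\le\tfrac12\|\nabla w\|_{L^2}^2+p^{C'}\Big(\int\rho^P\Big)^2.
\]
The Moser--Alikakos iteration \cite{Al} along $p\mapsto2p-\gamma+1$ gives the uniform bound.

The energy identity then bounds $\iint\rho|v|^2$. This gives equicontinuity in the Wasserstein distance and bounds the second moments on bounded time intervals. Together with the $L^2_tH^1_x$ bound on $\rho^P$ for one fixed $p$, it gives strong compactness in $L^1$ on such intervals. We may therefore pass to the limit in $\rho^\gamma$ and in the symmetrized interaction term. The initial energies converge, while $\mathcal F$ and $\iint\rho|v|^2$ are lower semicontinuous. So the limit is dissipative.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:narrow}]
By finite propagation and continuity, we may assume that the group is supported within $2W$ of $x(t)$. It then solves \eqref{eq:1d} with the additional drift generated by the other groups. Let $V$ be the sum of this drift and its own field. Then $M\dot x=\int\sigma V$.

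Let $M_+$ and $M_-$ be the masses to the right and left of $x+\zeta$, and use the same signs for integrals over these regions. The function $G$ in \eqref{eq:narrow} satisfies $G_\zeta=-M_+$, $G_{\zeta\zeta}=\sigma$, and
\[
G_t=D\sigma^\gamma+\frac{M_-}M\int_+\sigma V-\frac{M_+}M\int_-\sigma V.
\]
The external drift contributes at most $4LWM_+M_-/M$.

Since $\sigma$ is bounded, $\int|y-y'|^{-\vartheta}\sigma(y')\,dy'\le CM^{1-\vartheta}$. By \eqref{eq:K1}, pairs on the same side of $x+\zeta$ contribute at most $CM_+M_-M^{-\vartheta}$. So do pairs on opposite sides at distance less than $\sqrt\e$.

The remaining pairs on opposite sides have total mass at least $M_+M_-/2$, because $\sqrt\e\le cM$. They attract each other by \eqref{eq:K2}. The conditions on $LW^k$ and $W^{k-1}$ therefore give
\[
G_t\le C\,G_{\zeta\zeta}^\gamma-C^{-1}M_+M_-W^{1-k}.
\]
The difference $G-\Phi$ vanishes for $|\zeta|\ge2W$. At a positive maximum, $G_\zeta=\Phi'$ and $G_{\zeta\zeta}\le\Phi''$. With $\lambda=(1-|\zeta|/W)_+$, this gives $\sigma\le M\lambda/W$ and $M_+M_-\ge M^2\lambda^2/4$. Thus
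\[
G_t\le C(M/W)^\gamma\lambda^\gamma-(4C)^{-1}M^2W^{1-k}\lambda^2\le0,
\]
because $\gamma>2$ and $M^{\gamma-2}\le cW^{\gamma+1-k}$. Hence $\max(G-\Phi)_+$ is non-increasing and stays zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
We first treat point masses with kernel $f$. Let $J_i$ be the interval between $x_i$ and $x_{i+1}$. It contains all $x_j$ with $j>i+1$, and none with $j<i$. The quantity $\Gamma_i=\dot\ell_i/\ell_i$ equals
\begin{equation}\label{eq:Gamma}
(k-1)\sum_{j<i}\frac{M_j}{\ell_i}\int_{J_i}\frac{dy}{|x_j-y|^k}-\frac{M_i+M_{i+1}}{\ell_i^k}-\sum_{j>i+1}\frac{M_j}{\ell_i}\big(|x_j-x_i|^{1-k}+|x_j-x_{i+1}|^{1-k}\big).
\end{equation}
Write $\dot z_i=\Gamma_i-\Gamma_{i-1}=m_{i-1}\ell_{i-1}^{-k}\Psi_i$. Under \eqref{eq:range}, the prefactor is $(1+o(1))A_i/k^2$.

\emph{An infinite chain.} Take $M_j=m_j$ for all $j\in\mathbb Z$, with $|z_j|\le1$, and let $\omega$ range over $[\frac{k+1}2,k+1]$. From \eqref{eq:Gamma},
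\begin{equation}\label{eq:Psi}
\Psi_i=\phi(qe^{z_i})+(1+\mu)(1-\omega e^{-kz_i})+\sum_{j\le i-2}U_{ij}+\sum_{j\ge i+1}V_{ij},\qquad\phi(\xi)=\frac{(1-\xi)^{1-k}-1}\xi.
\end{equation}
Here $U_{ij}$ and $V_{ij}$ collect the terms with index $j$ in the first and last sums of \eqref{eq:Gamma}.

The term $U_{ij}$ is the difference of the averages of $|x_j-y|^{-k}$ over $J_i$ and $J_{i-1}$, multiplied by $(k-1)\mu^{j-i+1}\ell_{i-1}^k$. It depends only on $z_{j+1},\dots,z_i$. It and its first derivatives are bounded by $(Cq)^{i-1-j}$.

For the inner terms we have $V_{i,i+1}=O(\beta)$. For $j\ge i+2$,
\begin{equation}\label{eq:V}
|V_{ij}|\le Cq\mu^{j-i-1},\qquad|\partial V_{ij}/\partial x_j|\le C\mu^{j-i-1}/\ell_i,
\end{equation}
as long as $x_j$ stays at distance $\gtrsim\ell_{i+1}$ from $x_{i+1}$ and $\gtrsim\ell_i$ from $x_i$. Varying $z_l$ with $l>i$ moves only the points $x_j$ with $j>l$, at speed $O(\ell_l)$. It follows that
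\begin{equation}\label{eq:der}
\frac{\partial\Psi_i}{\partial z_i}=k\omega e^{-kz_i}+O(q),\qquad\Big|\frac{\partial\Psi_i}{\partial z_{i-l}}\Big|\le(Cq)^l,\qquad\Big|\frac{\partial\Psi_i}{\partial z_{i+l}}\Big|\le(C\beta)^l\quad(l\ge1).
\end{equation}
At $z\equiv0$, the value $\Psi_i=k-\omega+O(q)$ is independent of $i$ and continuous in $\omega$. We choose $\omega=k+O(q)$ to make it vanish.

\emph{Truncation.} Given a chain of length $n$, start from the infinite chain with the same $z_1,\dots,z_{n-1}$ and all other $z_j=0$. By \eqref{eq:der}, its $\Psi_i$ produce the linear term in \eqref{eq:zi} and the sums in $E_i$ and $E_n$.

Deleting the points with $j<0$ changes $\Psi_i$ by $O((Cq)^i)=O(q\omega^{-i})$.

Next, move each mass with $j\ge n+2$ onto $x_n$ or $x_{n+1}$, according to parity. For $i\le n-2$ the displacement is $O(\ell_n)$, so \eqref{eq:V} bounds the change in $\Psi_i$ by $\mu(C\beta)^{n-i}$. For $i=n-1$ and $i=n$, all terms involving these masses are $O(\mu\beta)$ and $O(\beta)$ respectively, both before and after the move.

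\emph{The last point.} Now move $x_{n+1}$ to its actual position, a distance $|\xi-q|\ell_{n-1}$. For $i\le n-3$, \eqref{eq:V} bounds the change in $\Psi_i$ by $C\mu(C\beta)^{n-1-i}|\xi-q|$. For $i=n-2$ the same bound holds with an extra factor $(1-\xi)^{1-k}$, since
\[
|(1-\xi)^{1-k}-(1-q)^{1-k}|\le C|\xi-q|(1-\xi)^{1-k}.
\]
For $i=n-1$, the last sum in $\Gamma_{n-1}$ contributes
\[
-\frac{\mu^3}{1-\mu^2}\Big(\frac{\ell_{n-2}}{\ell_{n-1}}\Big)^k\big(\xi^{1-k}+(1-\xi)^{1-k}\big)
\]
to $\Psi_{n-1}$, with a prefactor of size $\mu^2$. The change in the first summand defines
\[
P_{n-1}\asymp\mu^2(q^{1-k}-\xi^{1-k})=\omega\beta(1-e^{-(k-1)z_n}).
\]
The second summand and $\Gamma_{n-2}$ change $\Psi_{n-1}$ by $O(\mu^2|\xi-q|(1-\xi)^{1-k})$.

For $i=n$, formula \eqref{eq:Psi} shows that the change is
\[
(1+O(\mu))\,\omega(1-e^{-kz_n})+\phi(\xi)-\phi(q)+O(\beta)+O\big(q|\xi-q|(1-\xi)^{1-k}\big).
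\]
Since $\phi(\xi)-\phi(q)\asymp(\xi-q)(1-\xi)^{1-k}$, the last error is absorbed. This proves the stated equations for point masses.

\emph{Persistence of the groups.} We apply Lemma \ref{lem:narrow} to all groups at once, using finite propagation and continuity. Its second and third conditions follow from \eqref{eq:delta} and $k\vartheta<k-1$ when $R$ is small. The fourth holds for small $\e$.

Apart from the pair $(n-1,n+1)$, the field acting on group $j$ has $L\le C\omega^j$. This gives $LW^k/M\le CR^{k\delta}$. That pair stays at distance at least $10w_{n-1}$. It adds at most $C\mu^2$ to $LW^k/M$ for group $n-1$, and at most
\[
C\mu^{-2}(w_{n+1}/w_{n-1})^k\le Cq^{2k\delta}
\]
for group $n+1$. Hence all groups stay narrow.

\emph{From points to groups.} Diffusion does not move the center of a group. By \eqref{eq:K1} and \eqref{eq:delta}, self-interaction moves it with speed $O(M_j^{1-\vartheta})=O(r_j^{1+\delta})$. This contributes $O(R^\delta)$ to each $\Gamma_i$.

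Suppose first that $\xi\le\frac12$. For $j<i$, the term of group $j$ in $\Gamma_i$ is a difference quotient of its field. We use the second formula in \eqref{eq:K2}, replace groups by their centers, and replace $\kappa(y)$ by $\kappa(x_n)$. The error is $O(\omega^jr_j^\delta)$. For $j\ge i$ we use the first formula in \eqref{eq:K2}, with total error $O(\omega^ir_i^\delta)$.

Since $\omega q^\delta\le\frac12$, these errors sum to $O(R^\delta)$. Thus $\Gamma_i$ equals $\kappa(x_n)$ times \eqref{eq:Gamma}, up to $O(R^\delta)$. We have $\kappa(x_n)=1+O(R)$. For $R^\delta\le q$, the error is included in the term $Cq\omega^{-i}$ of $E_i$.

If $\xi\ge\frac12$, the same argument applies to every interaction except that of the pair $(n-1,n+1)$. This force has relative error $O(r_{n-1}^\delta/(1-\xi))$ and is always comparable to its point mass value. Its error therefore fits in the last term of \eqref{eq:Ei}. It also preserves $\dot z_n\asymp A_n(1-\xi)^{1-k}$, because whenever the relative error is not small, this force dominates $\dot z_n$.

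Finally, the same force bounds give $|\dot x_0|+|\dot\ell_0|\le Cm_0R^{1-k}=CR$.
\end{proof}

\end{document}
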